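# The universal KZB connection in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Higher-genus polylogarithms come from two flat connections on the configuration space of a fixed curve: the meromorphic connection of Enriquez and the single-valued DHS connection. We extend both to the moduli space $\mathcal M_{g,n}$, by closed formulas, for all $g\ge2$ and $n\ge1$. This solves the global extension problem of D'Hoker, Enriquez, Schlotterer and Zerbini. For $g\ge3$ both extensions take values in the Lie algebra generated by $\mathfrak{sp}_{2g}$ and the image of the first Johnson homomorphism. Finally, we prove that the KZB–Hitchin connections of all simple Lie algebras, at all noncritical levels, are specializations of the holomorphic extension.

## 1. Introduction

### 1.1. The problem and previous results

In genus 0, polylogarithms are generated by Drinfeld's universal KZ connection [Dr]. In genus 1, Levin–Racinet [LR] and Calaque–Enriquez–Etingof [CEE] constructed a universal KZB connection, in which the curve varies as well as the points.

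For $g\ge2$, Enriquez [En] constructed a meromorphic flat connection on the configuration space of a *fixed* curve, and Enriquez–Zerbini [EZ] made it explicit. A single-valued version, the DHS connection, was constructed in [DHS, DS].

The *global extension problem* [DESZ2] asks for flat extensions of these connections to Teichmüller space. The best previous result is [DESZ2, Theorem 1]. It extends the DHS connection locally, and only in the holomorphic directions. That paper leaves open the global extension, the antiholomorphic directions, and the extension of the Enriquez connection. It also expects relations with Hain's work [Ha2] and with the KZB–Hitchin connection [Be, TUY, Hi].

Two other constructions are related. Hain [Ha2, §15] proved the existence of a universal connection on Torelli space. Kawazumi [Ka] computed the variation of the monodromy of Chen's harmonic connection on a curve with one tangent vector; see also [Go].

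### 1.2. Lie algebras

Throughout, $g\ge2$ and $n\ge1$. Lie algebras are complex and completed with respect to weight. Let $H$ have a symplectic basis $a_i,b_i$ $(1\le i\le g)$, with $a_i\cdot b_j=\delta_{ij}$. Put
$$\mathfrak L_n=\mathrm{Lie}(a_i,b_i,t_1,\dots,t_n)\Big/\Big(\sum_i[b_i,a_i]+\sum_rt_r\Big).$$
This is free on $a_i,b_i,t_2,\dots,t_n$. Give $a_i,b_i,t_r$ the bidegrees $(1,0),(0,1),(1,1)$. The first degree is the *$a$-degree*, and the sum of the two is the *weight*. We write $[k]$ for the weight $k$ part and $+$ for the positive-weight part. Put $\mathfrak b=\mathrm{Lie}(b_1,\dots,b_g)$ and $x_i=\operatorname{ad}b_i$.

The Lie algebra $\mathfrak t_n=\hat{\mathfrak t}_{g,n}$ has generators $y^{(r)}$, linear in $y\in H$, and $t_{rs}$. For distinct $r,s,u$ its relations are
$$[y^{(r)},y'^{(s)}]=(y'\cdot y)\,t_{rs},\qquad [y^{(r)},t_{su}]=0,\qquad \sum_i[b_i^{(r)},a_i^{(r)}]+\sum_{s\ne r}t_{rs}=0 .$$
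Forgetting the point $r$ gives an exact sequence [Bez, NTU]
$$0\to\mathfrak L_{n-1}\xrightarrow{(r)}\mathfrak t_n\to\mathfrak t_{n-1}\to0,\qquad t_s^{(r)}=t_{rs}.\tag{1}$$

Let $\mathfrak h_n$ be the Lie algebra of derivations $D$ of $\mathfrak L_n$ with $Dt_r\in[t_r,\mathfrak L_n]$ for all $r$, modulo inner derivations. Its group $G_n=\mathrm{Sp}(H)\ltimes\exp\mathfrak h_n^+$ consists of the outer automorphisms sending each $t_r$ to a conjugate.

We use the Hamiltonian formalism of [Dr, Ko]. Let $\langle\,,\rangle$ be the universal invariant symmetric bilinear form on $\mathfrak L_n$, and let $F$ be an element of its target. Lift $F$ to the free Lie algebra on all the $a_i,b_i,t_r$. Define $\partial_yF$ by $\delta F=\sum_y\langle\delta y,\partial_yF\rangle$, where the $\delta y$ are new free generators. Set
$$D_Fa_i=\partial_{b_i}F,\qquad D_Fb_i=-\partial_{a_i}F,\qquad D_Ft_r=[t_r,\partial_{t_r}F].$$
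Since $\sum_y[y,\partial_yF]=0$, this is a derivation of $\mathfrak L_n$. Its class $\operatorname{ham}F\in\mathfrak h_n$ does not depend on the lift, and
$$\operatorname{ham}\langle t_r,t_r\rangle=0,\qquad[\operatorname{ham}F,\operatorname{ham}F']=\operatorname{ham}(D_FF').\tag{2}$$
By Lemma 1 below, $y^{(r)}\mapsto\operatorname{ham}\langle y,t_r\rangle$ embeds $\mathfrak t_n$ in $\mathfrak h_n$. Let $\mathfrak n_n$ be its normalizer. Lemma 1 also gives an explicit formula for the map $\mathfrak n_n\to\operatorname{Der}\mathfrak t_n$.

### 1.3. The forms on a fixed curve

Fix a closed oriented surface $S$ of genus $g$ with points $z_1,\dots,z_n$. Fix standard loops $A_i,B_i$ that cut $S$ into a polygon $\Delta$ containing these points. Let $\hat S$ be the Schottky cover, with deck group free on the $B_i$, and lift $\Delta$ to $\hat S$. For a 1-form $\psi$ on $\hat S$,
$$\oint_{\partial\Delta}\psi=\sum_i\int_{A_i}(1-B_i^*)\psi .\tag{3}$$

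Let $X$ be a point of the Teichmüller space $\mathcal T_{g,n}$. A $(1,0)$-form is *logarithmic* if it is smooth away from the marked points and equals $u\,dz/2\pi\mathrm i(z-z_r)$ near $z_r$, with $u$ smooth. We call $u(z_r)$ its *residue*. A form on $\hat S$ is *twisted* if $B_i^*\psi=e^{x_i}\psi$.

The **Enriquez form** $K$ is the unique twisted, meromorphic, logarithmic $\mathfrak L_n$-valued form with residue $t_r$ at $z_r\in\Delta$ and
$$\int_{A_i}K=\lambda_i:=\frac{x_i}{e^{x_i}-1}\,a_i .$$

Next choose a basis $\omega_i$ of holomorphic forms, and antiholomorphic forms $\chi_i$ with $\int\omega_i\wedge\chi_j=\delta_{ij}$. The **DHS form** is $J=\beta+\Phi$. Here $\beta=\sum\chi_ib_i$, and $\Phi$ is the unique $(1,0)$-form with
$$d\Phi+[\beta,\Phi]=\sum_rt_r\delta_{z_r},\qquad\int_S\Phi\wedge\chi_i=a_i .\tag{4}$$
Both $K$ and $\Phi$ have $a$-degree 1. Write $\Phi_k$ for the weight $k$ part, so $\Phi_1=\sum\omega_ia_i$.

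The periods of $\Phi_1+\beta$ identify $H$ with $H_1(S,\mathbb C)$. In this *flat frame*, $J$ is independent of all choices and the bigrading varies with $X$. Complex conjugation fixes $H_1(S,\mathbb R)$ and the $t_r$, and $\overline{\Phi_1}=\beta$.

We use the following known results, after a rescaling of generators. The $\mathfrak t_n$-valued forms
$$\mathbf K_n=\sum_rK\big(z_r;(z_s)_{s\ne r}\big)^{(r)},\qquad\mathbf J_n=\sum_rJ\big(z_r;(z_s)_{s\ne r}\big)^{(r)}$$
give flat connections $d+\mathbf K_n$ ([En], [EZ, §3.3]) and $d+\mathbf J_n$ ([DS]). They live on the fibres of $\mathcal T_{g,n}\to\mathcal T_g$, which are universal covers of configuration spaces. They are *equivariant* under the pure surface braid group $P_n$:
$$\gamma^*\mathbf K_n=\operatorname{Ad}_{\sigma(\gamma)}\mathbf K_n,\qquad\gamma^*\mathbf J_n=\mathbf J_n .$$
Here $\sigma$ sends the motion of $z_r$ along $A_i$ to $1$, and along $B_i$ to $\exp b_i^{(r)}$.

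### 1.4. Results

A Beltrami differential $\mu$ defines the deformation $X_s$ whose $(1,0)$-forms are the multiples of $dz+s\mu\,d\bar z$. Put $\mu(f\,dz)=\mu f\,d\bar z$ and $\bar\mu(f\,d\bar z)=\bar\mu f\,dz$. A quadratic differential $q\,dz^2$ with at most simple poles at the $z_r$ is the cotangent vector $\mu\mapsto\int q\mu\,dz\wedge d\bar z$.

By invariance of $\langle\,,\rangle$, both $\langle K,K\rangle$ and $\langle\Phi,\Phi\rangle$ are single-valued meromorphic quadratic differentials. By (2), $\operatorname{ham}$ kills their double poles. They therefore define $\mathfrak h_n$-valued $(1,0)$-forms on $\mathcal T_{g,n}$.

**Theorem A (the universal KZB connection).** *Put*
$$\boxed{\ \Theta=\tfrac12\operatorname{ham}\langle K,K\rangle .\ }$$

1. *$\Theta$ is holomorphic on $\mathcal T_{g,n}$, takes values in $\mathfrak n_n$, and satisfies $d\Theta=0=[\Theta,\Theta]$.*
2. *It restricts to $\mathbf K_n$ on the fibres. Its image in $\operatorname{Der}\mathfrak t_n$ is the unique flat equivariant extension of $\mathbf K_n$.*
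3. *$d+\Theta$ descends to a flat holomorphic $G_n$-bundle on the orbifold $\mathcal M_{g,n}$. Its monodromy is the outer action of the mapping class group on the prounipotent fundamental group of the punctured surface.*

**Theorem B (the global DHS connection).** *Let $T_{\bar\mu}$ be the derivation that kills the $b_i$ and $t_r$ and sends $a_i$ to $\int\chi_i\wedge\bar\mu\beta$. In the flat frame, define a 1-form $\Omega$ on $\mathcal T_{g,n}$ by*
$$\Omega^{1,0}=\tfrac12\operatorname{ham}\big(\langle\Phi,\Phi\rangle-\langle\Phi_1,\Phi_1\rangle\big),\qquad\Omega^{0,1}(\bar\mu)=\operatorname{ham}\int_S\big\langle\overline{\Phi_2}\wedge(\bar\mu\beta+T_{\bar\mu}\Phi)\big\rangle .$$
*Then $d+\Omega$ is flat and $\mathfrak n_n$-valued. It is equivariant under the whole mapping class group, acting through $\mathrm{Sp}(H)$. It restricts to $\mathbf J_n$ on the fibres, and its image in $\operatorname{Der}\mathfrak t_n$ is the unique flat $P_n$-invariant extension of $\mathbf J_n$.*

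For $g\ge3$, let $\mathfrak d_n\subset\mathfrak h_n$ be the closed subalgebra generated by $\mathfrak{sp}(H)$, by $\mathfrak t_n$, and by the elements $\operatorname{ham}\langle y,[y',y'']\rangle$ with $y,y',y''\in H$. For $g=2$, also adjoin the homogeneous components of the values of $\Theta$.

**Theorem C.** *Let $g\ge3$. Then $\Theta$ and $\Omega$ take values in $\mathfrak d_n$. They are related by a gauge transformation with values in $\mathrm{Sp}(H)\ltimes\exp\mathfrak d_n^+$.*

As a by-product we recover Hain's theorem [Ha2] that the graded Johnson image is generated in degree one, without using mixed Hodge structures.

Now let $\mathfrak g$ be a simple Lie algebra, with a basis $e_\alpha$ orthonormal for the normalized invariant form. Let $b_{i\alpha}$ be the coordinates on $\mathfrak g^g$, and put $\partial_{i\alpha}=\partial/\partial b_{i\alpha}$. Fix a level $\ell\ne-h^\vee$ and finite-dimensional irreducible modules $V_r$. The KZB connection $\nabla^{\rm KZB}$ acts on equivariant formal functions $\mathfrak g^g\to V_1\otimes\dots\otimes V_n$.

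In §7 we recall this connection and define a Lie algebra $\mathfrak q_n$ of differential operators modulo scalars. As in genus one [CEE], there is a homomorphism $\rho:\mathfrak t_n\to\mathfrak q_n$:
$$\rho(b_i^{(r)})=\sum_\alpha b_{i\alpha}e_\alpha^{(r)},\quad\rho(a_i^{(r)})=-\hbar\sum_\alpha e_\alpha^{(r)}\partial_{i\alpha},\quad\rho(t_{rs})=\hbar\sum_\alpha e_\alpha^{(r)}e_\alpha^{(s)}.\tag{5}$$

**Theorem D (universality).** *The map $\rho$ extends uniquely to a graded homomorphism $\mathfrak d_n\to\mathfrak q_n$. There is an invariant power series $\Pi=1+\cdots$ on $\mathfrak g^g$, with coefficients holomorphic on $\mathcal T_g$, such that*
$$\Pi\circ\nabla^{\rm KZB}\circ\Pi^{-1}=d+\rho(\Theta),\qquad\hbar=-\frac{2\pi\mathrm i}{\ell+h^\vee},$$
*as projective connections. The series $\Pi$ does not depend on $n$, $\ell$ or the $V_r$.*

**Method and scope.** As in [Ka], we differentiate the monodromy. This makes flatness automatic, and the work lies in computing the derivative. The formula for $\Theta$ is a universal form of the quadratic Hamiltonians of isomonodromic deformation (see [BZF]). We do not lift the connections to the Torelli Lie algebra of [Ha2], and we do not study them at the boundary of $\mathcal M_{g,n}$.

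## 2. Algebraic lemmas

For $D\in\mathfrak h_n$, choose a representative that kills $t_r$. It is unique up to $\mathbb C\operatorname{ad}t_r$, because the centralizer of a nonzero element of a free Lie algebra is its span. Reduction modulo $t_r$ therefore gives a homomorphism $p_r:\mathfrak h_n\to\operatorname{Der}\mathfrak L_{n-1}$.

**Lemma 1.**

(a) *The map $y^{(r)}\mapsto\operatorname{ham}\langle y,t_r\rangle$, for $y\in H$, embeds $\mathfrak t_n$ in $\mathfrak h_n$. The centre of $\mathfrak t_n$ is zero.*

(b) *For $D\in\mathfrak n_n$ and $y\in\mathfrak L_{n-1}$, we have $[D,y^{(r)}]=(p_r(D)y)^{(r)}$.*

(c) *We have $\mathfrak h_n[0]=\mathfrak{sp}(H)$ and $\mathfrak h_n[1]=\mathfrak t_n[1]+\operatorname{ham}\Lambda^3H$, with $\mathfrak h_n[1]/\mathfrak t_n[1]=\Lambda^3H/H$. Both $\mathfrak h_n[0]$ and $\mathfrak h_n[1]$ lie in $\mathfrak n_n$.*

*Proof.* (a) Number the points of $\mathfrak t_{n+1}$ by $0,\dots,n$. By the defining relations, our map is the outer action of $\mathfrak t_n$ on the ideal $\mathfrak L_n^{(0)}$ of (1). It suffices to show, for all $n\ge0$, that this ideal has zero centralizer in $\mathfrak t_{n+1}$.

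For $n=0$ this says that $\mathfrak L_0$ has zero centre, which is known [AK]. For $n\ge1$, forget the point $n$. By induction, a centralizing element lies in the free Lie algebra $\mathfrak L_n^{(n)}$. There it commutes with the independent elements $t_{0n}$ and $[a_1^{(n)},t_{0n}]$, so it is zero.

(b) A check on generators shows that $p_r|_{\mathfrak t_n}$ is the adjoint action on $\mathfrak L_{n-1}^{(r)}$. We have just shown that this action is faithful. Both sides of (b) lie in $\mathfrak t_n$ and have image $\operatorname{ad}(p_r(D)y)$.

(c) A derivation of weight 0 kills the $t_r$, hence kills $\sum[b_i,a_i]$, so it lies in $\mathfrak{sp}(H)$.

In weight 1, normalize $Dt_1=0$. Subtract the unique elements $y_r^{(r)}$, $r\ge2$, that make $D$ kill every $t_r$. Then $D$ kills $\sum[b_i,a_i]$. This forces $DH\subset\Lambda^2H$, and $D$ lies in the kernel $\Lambda^3H$ of the bracket on $H\otimes\Lambda^2H$. The elements $\sum_ry^{(r)}$ give the subspace $H\subset\Lambda^3H$. Finally, (2) gives
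$$[\operatorname{ham}F,y^{(r)}]=(D_Fy)^{(r)}\qquad(F\in S^2H\oplus\Lambda^3H,\ y\in H).\tag{6}$$
∎

**Lemma 2.** *Let $D$ be a derivation of $\mathfrak L_n$ of $a$-degree $p\ge0$, with $Dt_r=[t_r,\xi_r]$ and $\xi_1=0$. Let $F$ have $a$-degree $p+1$. Suppose that, when $a_i,t_2,\dots,t_n$ vary and the $b_i$ are fixed,*
$$\delta F=\sum_r\langle\delta t_r,\xi_r\rangle-\sum_i\langle\delta a_i,Db_i\rangle .\tag{7}$$
*Then the class of $D$ is $\operatorname{ham}F$.*

*Proof.* Write $F$ without $t_1$. Then $D-D_F$ kills all $b_i$ and all $t_r$. So the elements $u_i=(D-D_F)a_i$ satisfy $\sum b_iu_i=\sum u_ib_i$ in the free associative algebra on $a_i,b_i,t_2,\dots,t_n$. This element is invariant under cyclic rotation, and each of its words begins with a letter $b_i$. Hence all its letters are among the $b_i$. Since it has positive $a$-degree, it vanishes, and so does each $u_i$. ∎

## 3. Rigidity and monodromy

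Write $d_A=d+\operatorname{ad}A$. Locally, a smooth gauge transformation trivializes $\bar\partial+\beta$. By (4) it makes $\Phi$ meromorphic with simple poles, so $\Phi$ is logarithmic. In each weight, $K$ and $\Phi$ are found by solving finitely many normalized $\bar\partial$-equations. They therefore depend smoothly on the complex structure.

**Lemma 3.** *Let $\psi$ be an $\mathfrak L_n$-valued logarithmic form with zero residues at $z_2,\dots,z_n$. Then $\psi=0$ in each of the following cases.*

* *$\psi$ is twisted, closed away from the marked points, and has zero $A$-periods.*
* *$\psi$ is single-valued, $\int\psi\wedge\chi_i=0$ for all $i$, and $d_{\beta'}\psi=0$ away from the marked points for some smooth $\mathfrak L_n$-valued form $\beta'$.*

*Proof.* The lowest-weight term of $\psi$ is a meromorphic form on $S$ with at most one pole, which is simple. It is therefore holomorphic, and the normalization makes it zero. ∎

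Let $Y$ be a connected manifold with base point $*$. Let $\mathfrak u$ be a positively graded complete Lie algebra, and $\sigma:\pi_1(Y)\to\exp\mathfrak u$ a homomorphism. Let $d+A$ be a flat connection on $\tilde Y$ with $\gamma^*A=\operatorname{Ad}_{\sigma(\gamma)}A$. Its *monodromy* is the homomorphism $m$ defined by
$$dW=-AW,\qquad W(*)=1,\qquad\gamma^*W=\sigma(\gamma)\,W\,m(\gamma)^{-1}.$$

**Lemma 4.** *Let $A$ depend on a parameter, and denote the derivative by a dot. Suppose that a derivation $D$ of $\mathfrak u$ and a function $\xi:\tilde Y\to\mathfrak u$ satisfy*
$$\dot A+DA=d_A\xi,\qquad\gamma^*\xi=\operatorname{Ad}_{\sigma(\gamma)}\xi-(D\sigma(\gamma))\,\sigma(\gamma)^{-1}.\tag{8}$$
*Then $\dot m(\gamma)=-(D+\operatorname{ad}\xi(*))\,m(\gamma)$.*

*Proof.* Put $\zeta=(\dot W+DW)W^{-1}$. Then $d_A\zeta=-\dot A-DA$ and $\zeta(*)=0$. Hence $\zeta+\xi=\operatorname{Ad}_W\xi(*)$. Pull this back by $\gamma$ and use the second equation of (8). With $m=m(\gamma)$ we get $\xi(*)-m^{-1}(\dot m+Dm)=m^{-1}\xi(*)m$. ∎

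The equations (8) say that adding the component $D+\operatorname{ad}\xi$ in the parameter direction preserves flatness and equivariance. This gives the following consequence.

Let $d+\mathcal A$ be a flat $P_n$-equivariant connection on $\mathcal T_{g,n}$, with values in a nonnegatively graded complete Lie algebra. Suppose that its restriction to the fibres has positive weight. Then the fibre monodromy $M(\gamma)$, for $\gamma\in P_n$, regarded as a function of the base point, satisfies
$$d\log M(\gamma)=-[\mathcal A,\log M(\gamma)].\tag{9}$$
To see this, trivialize the fibration locally. By flatness, the weight 0 part of $\mathcal A(\partial_s)$ is constant on fibres. Apply Lemma 4 with $D=\operatorname{ad}\mathcal A(\partial_s)(*)$ and $\xi=\mathcal A(\partial_s)-\mathcal A(\partial_s)(*)$.

Now take $Y=S\setminus\{z_r\}$. Let $m^K_X$ be the monodromy of $K$, with $\sigma(A_i)=1$ and $\sigma(B_i)=e^{b_i}$. Let $m^J_X$ be the monodromy of $J$, with $\sigma=1$.

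Both send a loop around $z_r$ to a conjugate of $e^{t_r}$. In weight 1, $m^K$ sends $A_i$ to $a_i$ and $B_i$ to $b_i+\sum_j\tau_{ij}a_j$, where $\tau$ is the period matrix. In the flat frame, $m^J$ is the identity in weight 1. Since $\pi_1(Y)$ and $\mathfrak L_n$ are free of the same rank, both monodromies identify the Malcev Lie algebra of $\pi_1(Y)$ with $\mathfrak L_n$.

Modulo inner automorphisms, each monodromy is thus a map $m$ from $\mathcal T_{g,n}$ to a $G_n$-torsor. So $-dm\,m^{-1}$ is a flat $\mathfrak h_n$-valued connection form.

## 4. The variation of the monodromy

**Proposition 5.** *We have $-dm^K(m^K)^{-1}=\Theta$. In the flat frame, $-dm^J(m^J)^{-1}=\Omega$.*

Smooth Beltrami differentials that vanish near the $z_r$ span the tangent space, so we use only these. In each case below, $A$ is $K$ or $J$. We construct a smooth function $\xi$ with $\xi(z_1)=0$. We define $D$ on the free generators, always with
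$$Dt_r=[t_r,\xi(z_r)]\qquad(r\ge2).$$
Put $E=\dot A+DA-d_A\xi$. Each of its three terms is $d_A$-closed away from the marked points. We shall deduce $E=0$ from Lemma 3. The residue of $E$ at $z_1$ then gives $Dt_1=0$. Lemma 4 gives $-\dot m\,m^{-1}=D$ in $\mathfrak h_n$, and Lemma 2 identifies $D$.

### 4.1. The Enriquez form

The form $\partial_{\bar s}K$ is closed, twisted and of type $(1,0)$. It has zero residues and zero $A$-periods, so it vanishes. Hence $m^K$ is holomorphic.

Let the dot denote $\partial_s$ at $s=0$. The form $\dot K$ is smooth, closed and twisted, and $\dot K^{0,1}=\mu K$. Its periods vanish on all lifts of the $A_i$, and these generate $H_1(\hat S)$. So $\dot K=d\xi$ on $\hat S$.

The function $B_i^*\xi-e^{x_i}\xi$ is constant. Define $Db_i$, and then $Da_i$, by
$$B_i^*\xi=e^{x_i}\Big(\xi-\frac{1-e^{-x_i}}{x_i}Db_i\Big),\qquad D\lambda_i=\int_{A_i}[K,\xi].\tag{10}$$
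This is possible because the power series in $x_i$ that occur are invertible. The derivation $D$ has $a$-degree 1.

The first equation of (10) is the second equation of (8). It implies that $E=DK-[K,\xi]$ is twisted. As $E$ has type $(1,0)$, we have $dE=d_KE=0$. Its $A$-periods and its residues at $z_2,\dots,z_n$ vanish by construction. So $E=0$.

Put $F=\frac12\int\langle K\wedge\mu K\rangle$, and vary the $a_i$ and $t_r$. By Stokes' theorem and (3),
$$\delta F=\int_\Delta\langle\delta K\wedge d\xi\rangle=\sum_r\langle\delta t_r,\xi(z_r)\rangle+\sum_i\int_{A_i}(B_i^*-1)\langle\delta K,\xi\rangle .$$
By (10), the $i$-th integral is
$$-\Big\langle\frac{x_i}{e^{x_i}-1}\delta a_i,\ \frac{1-e^{-x_i}}{x_i}Db_i\Big\rangle=-\langle\delta a_i,Db_i\rangle ,$$
because $x_i$ is skew-adjoint. This is (7). Hence $D=\operatorname{ham}F=\Theta(\mu)$.

### 4.2. The DHS form: holomorphic directions

In the flat frame, $-dm^J(m^J)^{-1}$ has no weight 0 part. Its positive-weight part transforms tensorially under $\mathrm{Sp}(H)$-valued changes of frame. We may therefore compute in any moving frame $(a_i,b_i)$, treating these symbols as constant, and then discard weight 0.

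Take the $\chi_i$ to be the conjugates of the $A$-normalized holomorphic forms, and let the dot denote $\partial_s$. Then $\dot\chi_i=0$ and $\dot\beta=0$. Differentiating (4) gives
$$d_\beta\dot\Phi=0,\qquad\int\dot\Phi\wedge\chi_i=0,\qquad\dot\Phi^{0,1}=\mu\Phi .$$
By elliptic regularity, $\dot\Phi$ is smooth. By the Hodge decomposition, $\dot\Phi^{1,0}=\partial\xi$ for a smooth function $\xi$.

The form $d_\beta\xi-\dot\Phi$ is $d_\beta$-closed and of type $(0,1)$, so it is antiholomorphic. Define $D$, of $a$-degree 1, by
$$\sum_i\chi_i\,Db_i=d_\beta\xi-\dot\Phi,\qquad Da_i=\int[\Phi,\xi]\wedge\chi_i .$$
Then $E=D\Phi-[\Phi,\xi]$ is logarithmic, and $d_\beta E=d_JE=0$. Lemma 3 gives $E=0$.

For $F=\frac12\int\langle\Phi\wedge\mu\Phi\rangle$, Stokes' theorem and (4) give
$$\delta F=\int\Big\langle\delta\Phi\wedge\Big(d_\beta\xi-\sum_i\chi_iDb_i\Big)\Big\rangle=\sum_r\langle\delta t_r,\xi(z_r)\rangle-\sum_i\langle\delta a_i,Db_i\rangle .$$
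So $D=\operatorname{ham}F$. Its positive-weight part is $\Omega^{1,0}(\mu)$.

### 4.3. The DHS form: antiholomorphic directions

Now take the $\omega_i$ to be $A$-normalized, and let the dot denote $\partial_{\bar s}$. Then $\dot\omega_i=0$, and
$$d_\beta\dot\beta=0,\qquad\dot\beta^{1,0}=\bar\mu\beta,\qquad\int\omega_i\wedge\dot\beta=0 .$$
The form $\dot\Phi$ is logarithmic with zero residues.

Put $T=T_{\bar\mu}$. It lies in $\mathfrak{sp}(H)$, because $\int\chi_i\wedge\bar\mu\chi_j$ is symmetric in $i,j$. By (4), $d_\beta T\Phi=0$ as a current, so $T\Phi$ is smooth. The definition of $T$ gives $\int(\bar\mu\beta+T\Phi)\wedge\chi_i=0$. Hence there is a smooth $\mathfrak b$-valued function $\xi$ with
$$\partial\xi=\bar\mu\beta+T\Phi .$$
As before, $d_\beta\xi-\dot\beta-T\Phi$ is antiholomorphic. Put $D=T+D'$, where $D'$ has $a$-degree 0 and
$$\sum_i\chi_i\,D'b_i=d_\beta\xi-\dot\beta-T\Phi,\qquad D'a_i=\int\big([\Phi,\xi]-\dot\Phi\big)\wedge\chi_i .$$
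Then $E=\dot\Phi+D'\Phi-[\Phi,\xi]$, and this vanishes by Lemma 3.

We have $D'b_i=\int\omega_i\wedge[\beta,\xi]$. Both $D'b_i$ and $\xi$ lie in $\mathfrak b$. So Lemma 2 gives $D'=\operatorname{ham}F$, with
$$F=\sum_r\langle t_r,\xi(z_r)\rangle-\sum_i\langle a_i,D'b_i\rangle=\int\Big\langle\sum_rt_r\delta_{z_r}-[\beta,\Phi_1],\ \xi\Big\rangle .$$
By (4), the current in the last bracket is $d\Phi_2$. It is real, since $\overline{\Phi_1}=\beta$, so it also equals $d\overline{\Phi_2}$. Therefore $F=\int\langle\overline{\Phi_2}\wedge\partial\xi\rangle$. Thus $D'=\Omega^{0,1}(\bar\mu)$, and this is the positive-weight part of $D$. Proposition 5 is proved. ∎

## 5. Proof of Theorems A and B

**Flatness and descent.** Both connections are flat by Proposition 5, and $\Theta$ is holomorphic because $m^K$ is. The forms $d\Theta$ and $[\Theta,\Theta]$ have $a$-degrees 1 and 2, so they vanish separately.

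For a mapping class $\gamma$, the map $X\mapsto m^K_{\gamma X}\,\gamma_*\,(m^K_X)^{-1}$ is a holomorphic factor of automorphy that preserves $d+\Theta$. This proves A(3). The form $J$ is natural under diffeomorphisms, so $\Omega$ is equivariant under the mapping class group.

**Restriction to the fibres.** Fix the complex structure and move $z_1,\dots,z_n$ inside small discs. Consider $\mathbf K_{n+1}$, with the extra point $z_0$ outside these discs. Its $z_0$-component is $K$.

Its component along the motion is a $\mathfrak t_{n+1}$-valued function of $z_0$. The image of this function in $\mathfrak t_n$ is the corresponding component of $\mathbf K_n$, since setting a residue to zero removes a marked point from the Enriquez form. That image does not depend on $z_0$. So the function acts on $\mathfrak L_n^{(0)}$ as $D+\operatorname{ad}\xi(z_0)$, where the class of $D$ is this component of $\mathbf K_n$.

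Flatness and equivariance of $\mathbf K_{n+1}$ give (8). By Lemma 4 and Proposition 5, $\Theta$ restricts to $\mathbf K_n$. The same argument with $\mathbf J_{n+1}$ applies to $\Omega$.

**Equivariance of $\Theta$.** By equivariance of $\mathbf K_{n+1}$, moving $z_1,\dots,z_n$ along $\gamma\in P_n$ replaces $K$ by its image under the automorphism $\sigma(\gamma)$. By (2), $\gamma^*\Theta=\operatorname{Ad}_{\sigma(\gamma)}\Theta$.

**The normalizer and uniqueness.** The monodromies $M(\gamma)$ of $\mathbf K_n$ lie in $\exp\mathfrak t_n$. The weight 1 parts of their logarithms span $\mathfrak t_n[1]$, so these logarithms generate $\mathfrak t_n$ topologically. By (9),
$$d\log M(\gamma)=-[\Theta,\log M(\gamma)].\tag{11}$$
The left side lies in $\mathfrak t_n$, so $\Theta$ normalizes $\mathfrak t_n$. Every flat equivariant extension with values in $\operatorname{Der}\mathfrak t_n\supset\mathfrak t_n$ satisfies the same equation, and is therefore determined on generators. The proof for $\Omega$ is identical. ∎

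Since $\Theta$ raises the $a$-degree, (11) can be solved by iteration. Each coefficient of $M(\gamma)$ is thus a finite linear combination, with constant coefficients, of iterated integrals of the coefficients of $\Theta$. These closed holomorphic forms play the part of the Eisenstein series. Indeed, for $g=n=1$ our formula reads $\Theta=\frac12\operatorname{ham}\langle a,u^2\wp(u)a\rangle\,d\tau$, with $u=\operatorname{ad}b/2\pi\mathrm i$.

## 6. Proof of Theorem C

Let $g\ge3$. By Lemma 1, $\mathfrak t_n\subset\mathfrak d_n\subset\mathfrak n_n$, and $\mathfrak d_n$ contains $\mathfrak h_n[0]$ and $\mathfrak h_n[1]$. Subscripts on $\Omega$ and $\Theta$ denote weights.

### 6.1. The connection $\Omega$

We use three classical facts. Let $\Gamma_g$ be the mapping class group, and let $Q$ be a finite-dimensional algebraic $\mathrm{Sp}(H)$-module.

**(i)** Restriction to the Torelli group, together with the Johnson homomorphism, embeds $H^1(\Gamma_g,Q)$ in $\operatorname{Hom}_{\rm Sp}(\Lambda^3H/H,Q)$. This follows from theorems of Johnson [Jo] and Raghunathan; see [Ha1, §5].

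**(ii)** At a general point of $\mathcal M_g$, the tangent lines of complete curves span the tangent space. Indeed, the Satake compactification is projective and its boundary has codimension 2 [HM, Ch. 2]. A general one-dimensional linear section through the point misses the boundary and has a general tangent direction there.

**(iii)** Grade $Q$ by $c=(a\text{-degree})-(b\text{-degree})$, which is the eigenvalue of an element of $\mathfrak{sp}(H)$. Give a $(p,q)$-form with values in degree $c$ the *type* $p-q-c$. On the base of a family of smooth curves over a compact Riemann surface, a closed $Q$-valued 1-form of a single type is harmonic.

To see (iii), write $d=D'+D''$, where the two terms change the type by $+1$ and $-1$. Both kill such a form. Deligne's Kähler identities [Zu, §2] express their adjoints as multiples of $[\Lambda,D'']$ and $[\Lambda,D']$. These also kill the form, since $\Lambda$ vanishes on 1-forms.

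Modulo $\mathfrak t_n$, the form $\Omega$ vanishes on the connected fibres of $\mathcal T_{g,n}\to\mathcal T_g$. By flatness it descends to a $\Gamma_g$-equivariant form on $\mathcal T_g$. By Proposition 5, the periods of $\Omega_1\bmod\mathfrak t_n$ on the Torelli group give the Johnson homomorphism to $\Lambda^3H/H$, up to sign.

Let $k\ge2$, and suppose that $\Omega_j$ is $\mathfrak d_n$-valued for $j<k$. Let $\psi$ be the image of $\Omega_k$ in $Q=\mathfrak n_n[k]/\mathfrak d_n[k]$. Flatness gives $d\psi=0$. By (i), there is $u\in\operatorname{Hom}_{\rm Sp}(\Lambda^3H/H,Q)$ such that $\psi-u\Omega_1$ is the differential of an equivariant function.

By the formulas of Theorem B, $\Omega_k^{1,0}$ has bidegree $(1,k-1)$ and $\Omega_k^{0,1}$ has bidegree $(0,k)$. So $\psi$ has type $k-1$, whereas $u\Omega_1$ has type 0.

Pull back to a smooth finite cover of a complete curve, chosen to carry a family of curves. By (iii), $\psi-u\Omega_1$ is harmonic. It is also exact, so it is zero. The two types differ, so $\psi$ vanishes on the curve. By (ii) and continuity, $\psi=0$. By induction, $\Omega$ is $\mathfrak d_n$-valued.

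In particular, the Torelli group acts through $\exp\mathfrak d_n^+$. Together with Johnson's surjectivity in weight 1, this shows that the graded Johnson image in $\mathfrak h_n$ is $\mathfrak d_n^+$.

### 6.2. The connection $\Theta$

Write $J$ in the frame of the $A$-normalized $\omega_i$, and put $\phi_X=m^K_X(m^J_X)^{-1}\in G_n$.

**Step 1: $\phi$ does not raise the $a$-degree.** We adapt the comparison in [DESZ1]. Since $\exp\mathfrak b$ is prounipotent, there is a smooth map $G:\hat S\to\exp\mathfrak b$ with $B_i^*G=Ge^{-b_i}$. Replacing $G$ by $e^uG$, with $u$ a function on $S$ of weight $k$, changes the weight $k$ part of $G\bar\partial(G^{-1})$ by $-\bar\partial u$. By induction on the weight, we can arrange that $G\bar\partial(G^{-1})=\sum\chi_ib_i'$ with $b_i'\in\mathfrak b$.

The form $J'=G\,d(G^{-1})+\operatorname{Ad}_GK$ is single-valued and flat. It has monodromy $m^K$ and $a$-degree at most 1. Define an endomorphism $\phi'$ by
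$$b_i\mapsto b_i',\qquad a_i\mapsto\int J'\wedge\chi_i,\qquad t_r\mapsto\operatorname{Ad}_{G(z_r)}t_r\quad(r\ge2).$$
Lemma 3 gives $J'=\phi'(J)$. So $\phi'$ represents $\phi$, and it does not raise the $a$-degree.

**Step 2: a multitwist.** Let $\theta$ be the product of Dehn twists along curves parallel to the $A_i$, chosen so that $\theta(B_i)=B_iA_i$. It fixes the $A_i$ and the loops around the $z_r$. Put $X'=\theta^*X$.

Pullback by $\theta$ preserves the defining conditions of $K$ and $J$. Hence $m_{X'}=m_X\theta_*$ for both monodromies, and $\phi_{X'}=\phi_X$.

Under $\log m_X^K$, the loops $A_i$, $B_i$ and the loop around $z_r$ have terms of lowest $a$-degree $\lambda_i$, $b_i$ and $t_r$. Therefore $m^K_{X'}(m^K_X)^{-1}=1+U+\cdots$, where $U$ is a derivation of $a$-degree 1 and the remaining terms have higher $a$-degree. Moreover, $Ut_r=0$ and $U(e^{b_i})=e^{b_i}\lambda_i$. The last equation means
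$$Ub_i=\frac{x_i}{1-e^{-x_i}}\lambda_i .$$
By Proposition 5 and Lemma 2,
$$N:=\int_X^{X'}\Theta=-U=\tfrac12\operatorname{ham}\sum_i\Big\langle a_i,\frac{(x_i/2)^2}{\sinh^2(x_i/2)}\,a_i\Big\rangle .$$

The weight 0 part $N_0$ sends $b_i$ to $-a_i$. Let $N^-\in\mathfrak{sp}(H)$ send $a_i$ to $-b_i$ and kill the $b_i$. Then $N_0$ and $N^-$ are the raising and lowering operators of an $\mathfrak{sl}_2$ with grading $c$. For $k>0$, $N_k$ is a multiple of $\operatorname{ham}\sum_i\langle[b_i,a_i],x_i^{k-2}[b_i,a_i]\rangle$, and it is zero for odd $k$. Hence $[N^-,N_k]=0$.

**Step 3: induction.** The argument is modelled on Deligne's splitting of limit mixed Hodge structures. Write $\phi=e^y\phi_0$, with $\phi_0\in\mathrm{Sp}(H)$ and $y\in\mathfrak h_n^+$. By Step 1, $y$ has $a$-degrees $-1$ and $0$ only. By §6.1,
$$d+\Theta=e^y(d+\Omega')e^{-y}$$
for a $\mathfrak d_n$-valued form $\Omega'$.

Suppose that $y_j\in\mathfrak d_n$ for $j<k$. Let $f=f^{-1}+f^0$ be the image of $y_k$ in $\mathfrak h_n[k]/\mathfrak d_n[k]$, split by $a$-degree. In this quotient, $\Theta_k=-df-[\Theta_0,f]$. Separating $a$-degrees gives
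$$df^{-1}=0,\qquad df^0=-[\Theta_0,f^{-1}],\qquad\Theta_k=-[\Theta_0,f^0].$$
Both components of $f$ have $c<0$, and $\operatorname{ad}N_0$ is injective in these degrees.

Integrate the second equation from $X$ to $X'$. Since $f(X')=f(X)$, we get $[N_0,f^{-1}]=0$. So $f^{-1}=0$ and $f^0$ is constant. Integrating the third equation now gives $N_k=-[N_0,f^0]$.

In a finite-dimensional $\mathfrak{sl}_2$-module, the kernel of the lowering operator meets the image of the raising operator in zero. So $[N_0,f^0]=0$, and $f^0=0$. By induction $y$ is $\mathfrak d_n$-valued, and hence so is $\Theta$. ∎

## 7. Proof of Theorem D

### 7.1. Differential operators

Put $R=\mathbb C[[\mathfrak g^g]]$ and $b_i=\sum b_{i\alpha}e_\alpha$. Let $\mathcal U=U(\mathfrak g)^{\otimes n}$, with centre $Z$. The letter $V$ denotes a product $V_1\otimes\dots\otimes V_n$ of finite-dimensional irreducible modules.

Let $\mathcal D_n$ be the algebra of invariant polynomial differential operators on $\mathfrak g^g$ with coefficients in $\mathcal U$, modulo those that kill every $(R\otimes V)^{\mathfrak g}$. Give $b_{i\alpha},\partial_{i\alpha},\hbar$ the weights $1,-1,2$. Let $\mathfrak q_n$ be the Lie algebra $\mathcal D_n[\hbar^{\pm1}]/Z[\hbar^{\pm1}]$, completed in the direction of positive weight.

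On invariants, the operators (5) satisfy
$$\sum_i[\rho(b_i^{(r)}),\rho(a_i^{(r)})]+\sum_{s\ne r}\rho(t_{rs})=\hbar(g-1)\sum_\alpha(e_\alpha^{(r)})^2\in\hbar Z .$$
The other relations of $\mathfrak t_n$ are immediate, so $\rho$ is a homomorphism.

**Lemma 6.** *The centralizer of $\rho(\mathfrak t_n)$ in $\mathfrak q_n$ is zero.*

*Proof.* Let $P\in\mathcal D_n$ commute modulo $Z$ with all $\rho(b_i^{(r)})$ and $\hbar^{-1}\rho(a_i^{(r)})$. We must show that $P\in Z$.

Since $g\ge2$, a general tuple $(b_i)$ generates $\mathfrak g$. Its orbit under the adjoint group is closed, with trivial stabilizer. Let $\Sigma$ be a small transversal to this orbit. An invariant operator has a radial part, which is a differential operator on $\Sigma$ with coefficients in $\mathcal U$.

If the $V_r$ are modules for the adjoint group, then equivariant polynomials realize all finite jets of maps $\Sigma\to V$, by reductivity. Such modules separate the elements of $\mathcal U$. So the radial part is well defined and injective on $\mathcal D_n$.

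Let the radial part of $P$ have order $m$. Write its full symbol as $P_m+P_{m-1}+\cdots$, in cotangent coordinates $(u_j,p_j)$. Since $Z\cap[\mathfrak g^{\oplus n},\mathcal U]=0$, the symbol $P_m$ commutes with every $b_i^{(r)}$. Hence it is $Z$-valued. If $m\ge1$, the next order gives
$$\sum_j\frac{\partial P_m}{\partial p_j}\Big(\frac{\partial b_i}{\partial u_j}\Big)^{(1)}+[P_{m-1},b_i^{(1)}]\in Z .$$

Evaluate this in $\operatorname{End}V$, with $V_1$ nontrivial. Then $v=\sum_j(\partial P_m/\partial p_j)\,\partial/\partial u_j$ is a tangent vector to $\Sigma$. Project $\operatorname{End}V$ onto $\mathfrak g^{(1)}$, equivariantly for $\mathfrak g^{\oplus n}$. We obtain $v(b_i)=[b_i,y]$ for some $y\in\mathfrak g$ independent of $i$. So $v$ is also tangent to the orbit, and $v=0$. As this holds for all such $V$, we get $P_m=0$, a contradiction.

So $P$ is multiplication by a $Z$-valued invariant function $f$. Its commutator with $\rho(a_i^{(1)})$ is $\hbar\sum_\alpha(\partial_{i\alpha}f)e_\alpha^{(1)}$. This is central for all $i$ only if $df=0$. ∎

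Call a homogeneous element $D\in\mathfrak n_n$ *realizable* if some $P\in\mathfrak q_n$ of the same weight satisfies
$$[P,\rho(y)]=\rho([D,y])\qquad\text{for all }y\in\mathfrak t_n .$$
By Lemma 6, $P=:\rho(D)$ is unique. The realizable elements therefore span a subalgebra, and $\rho$ is a homomorphism on it.

This subalgebra contains $\mathfrak t_n$. It contains $\mathfrak{sp}(H)$, realized by the operators
$$\hbar^{-1}\sum_\alpha b_{i\alpha}b_{j\alpha},\qquad\sum_\alpha b_{i\alpha}\partial_{j\alpha},\qquad\hbar\sum_\alpha\partial_{i\alpha}\partial_{j\alpha}.$$
For $g\ge3$, formula (6) shows that the function $\hbar^{-1}(b_1,[b_2,b_3])$ realizes $\operatorname{ham}\langle b_1,[b_2,b_3]\rangle$. This element generates the $\mathfrak{sp}(H)$-module $\Lambda^3H/H$. So $\rho$ extends uniquely to $\mathfrak d_n$ for $g\ge3$. For $g=2$ the same will follow from §7.4.

### 7.2. The KZB connection

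We recall the standard construction [Be, TUY, Fe, BZF; FBZ, Ch. 17–18]. We use the chart of bundles with constant transition functions $e^{b_i}$. Put $\kappa=\ell+h^\vee$, and choose local coordinates at the $z_r$. Let $\mathbb M$ be the tensor product of the level $\ell$ Weyl modules induced from the $V_r^*$.

A *Ward pair* $(\xi,v)$ consists of a formal vector field $v$ on $\mathfrak g^g$ and a meromorphic function $\xi:\hat S\to\mathfrak g\otimes R$. The poles of $\xi$ must lie above the $z_r$ and have bounded order, and
$$B_i^*\xi=e^{x_i}\xi+v(e^{b_i})e^{-b_i}.$$
A *correlation function* is a linear map $\Psi:\mathbb M\to R$, extended $R$-linearly, such that $v\Psi(u)+\Psi(\xi u)=0$ for all Ward pairs and all $u\in\mathbb M$. Here $\xi$ acts through its Laurent expansions at the $z_r$. The facts we use are the following.

* **(K1)** Ward pairs exist with arbitrary polar parts, and are unique up to adding a constant to $\xi$. Restriction to $V^*\subset\mathbb M$ identifies correlation functions with $(R\otimes V)^{\mathfrak g}$.
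* **(K2)** The KZB connection is $\nabla_\partial\Psi=\partial\Psi+\Psi\circ\sum c_{rm}L_m^{(r)}$. The $L_m$ are the Sugawara operators, and the scalars $c_{rm}$ depend only on the deformation of the pointed curve. For the motion of $z_r$ it is $\partial_{z_r}\Psi-\Psi\circ L_{-1}^{(r)}$. Up to scalars independent of $b$, the connection is flat and independent of choices.

Replacing $z_r$ by $B_iz_r$ replaces $\Psi$ by $e^{b_i^{(r)}}\Psi$. The $L_m$ commute with $\mathfrak g$, so the connection is $P_n$-equivariant through $\rho\sigma$.

Each $\kappa L_m$ is quadratic in the currents. Applying the Ward identity twice turns it into an invariant operator of order at most 2, plus $\ell$ times a function. Both are independent of $\ell$ and $V$. Since $\ell/\kappa=1-h^\vee/\kappa$, we can write $\nabla^{\rm KZB}=d+\mathcal K$, where $\mathcal K$ is affine in $\hbar$ and has nonnegative weights.

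By Lemma 6, an element of $\mathcal D_n$ that acts by a scalar for every $V$ lies in $Z$. Hence $d+\mathcal K$ is a well-defined, flat, equivariant $\mathfrak q_n$-valued connection.

### 7.3. Comparison on the fibres

Choose an auxiliary point $z_0\in\Delta$. Let $(\xi_\alpha,v_\alpha)$ be the Ward pair with $\xi_\alpha(z_0)=0$ whose only pole in $\Delta$ has the form
$$\xi_\alpha=\frac{e_\alpha}{z-z_1}+c_\alpha+O(z-z_1).$$
On $V^*$ we have $L_{-1}=\kappa^{-1}\sum e_\alpha[-1]e_\alpha$. So the $dz_1$-component of $\mathcal K$ is
$$\mathcal K^{[1]}=\frac{\hbar\,dz_1}{2\pi\mathrm i}\sum_\alpha e_\alpha^{(1)}\Big(v_\alpha-\sum_{s\ge2}\xi_\alpha(z_s)^{(s)}-c_\alpha^{(1)}\Big).\tag{12}$$

Let $K'$ be the Enriquez form for the points $z_0,z_2,\dots,z_n$, written in the free generators $a_i,b_i,t_2,\dots,t_n$. The $dz_1$-component of $\mathbf K_n$ is $\mathbf K_n^{[1]}=K'(z_1)^{(1)}$. Substitute arbitrary elements of $\mathfrak g$ for the $a_i$ and $t_s$, and apply the residue theorem to $(K',\xi_\alpha)$ on $\Delta$. The boundary terms are computed as in §4.1, and we get
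$$2\pi\mathrm i\,\big(K'(z_1),e_\alpha\big)=-\Big(\sum_i\big(a_i,v_\alpha(b_i)\big)+\sum_{s\ge2}\big(t_s,\xi_\alpha(z_s)\big)\Big)dz_1 .\tag{13}$$

For a word $w$ in the $x_i$, induction on its length gives
$$\rho\big((wt_s)^{(1)}\big)=\hbar\sum_\alpha(we_\alpha)^{(1)}e_\alpha^{(s)},\qquad\rho\big((wa_j)^{(1)}\big)\equiv-\hbar\sum_\alpha(we_\alpha)^{(1)}\partial_{j\alpha}.$$
The second formula holds modulo $\hbar R\otimes(\mathfrak g\oplus S^2\mathfrak g)^{(1)}$, where $S^2\mathfrak g\subset U(\mathfrak g)$ by symmetrization. Comparing (12) with (13), and treating each point in the same way, we find
$$\mathcal K^{[r]}=\rho(\mathbf K_n^{[r]})+\hbar\,\varphi(z_r)^{(r)},\tag{14}$$
where $\varphi$ takes values in $(R\otimes(\mathfrak g\oplus S^2\mathfrak g))^{\mathfrak g}$.

The form $\varphi$ is built from the $c_\alpha$ and the coefficients of the $a_j$ in $K'$. These do not depend on $n$ or on $z_2,\dots,z_n$. The constant term of $\varphi$ is central, and we discard it. The case $n=1$ of (14) then shows that $\varphi$ is independent of the choices. It also shows that $\varphi$ is a twisted holomorphic form on $\hat S$, depending holomorphically on the point of $\mathcal T_g$.

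**Lemma 7.** *Conjugation by a series $\Pi$ as in Theorem D makes $\varphi$ zero.*

*Proof.* Let $q\ge1$ be the lowest polynomial degree occurring in $\varphi$. The term of degree $q$ is single-valued and holomorphic, so it equals $\sum\omega_i\varphi_i(b)$, with the $\omega_i$ $A$-normalized.

Take $n=2$. Both $\mathcal K$ and $\rho(\mathbf K_2)$ are flat on the fibres, so (14) gives
$$[\rho(\mathbf K_2^{[1]}),\varphi(z_2)^{(2)}]+[\varphi(z_1)^{(1)},\rho(\mathbf K_2^{[2]})]=0\quad\text{in }\mathfrak q_2 .$$
The term of lowest polynomial degree in $\rho(\mathbf K_2^{[r]})$ is $\sum_i\omega_i(z_r)\rho(a_i^{(r)})$. In degree $q-1$ we therefore obtain, for all $i,j$,
$$\sum_\alpha\big(e_\alpha\otimes\partial_{i\alpha}\varphi_j-\partial_{j\alpha}\varphi_i\otimes e_\alpha\big)\in Z .$$
This element lies in $\mathfrak g\otimes U(\mathfrak g)+U(\mathfrak g)\otimes\mathfrak g$, which has no nonzero $\mathfrak g\oplus\mathfrak g$-invariants. So it vanishes.

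Its component in $\mathfrak g\otimes S^2\mathfrak g$ shows that the $S^2\mathfrak g$-part of $\varphi_j$ is constant, hence zero. Its component in $\mathfrak g\otimes\mathfrak g$ shows that $\sum_i(\varphi_i,db_i)$ is closed. Write this form as $-df$, with $f$ an invariant homogeneous polynomial of degree $q+1$.

Conjugating the connection by $e^f$ replaces $\mathcal K^{[r]}$ by $\mathcal K^{[r]}-[\mathcal K^{[r]},f]$. This preserves the shape of (14) and the properties of $\varphi$, and it removes the term of degree $q$. Iterate, and let $\Pi$ be the product of the factors $e^f$. Like $\varphi$, it is independent of $n$, $\ell$ and $V$. ∎

### 7.4. Comparison in all directions

Write $\Pi\nabla^{\rm KZB}\Pi^{-1}=d+\mathcal K'$. This connection is flat and equivariant, and it restricts to $\rho(\mathbf K_n)$ on the fibres. Its fibre monodromy is therefore $\rho(M(\gamma))$. By (9) and (11),
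$$[\mathcal K',\rho(\log M(\gamma))]=-d\rho(\log M(\gamma))=\rho([\Theta,\log M(\gamma)]).$$
The elements $\log M(\gamma)$ generate $\mathfrak t_n$ topologically. Hence $[\mathcal K',\rho(y)]=\rho([\Theta,y])$ for all $y\in\mathfrak t_n$. So every homogeneous component of every value of $\Theta$ is realizable, and $\rho(\Theta)=\mathcal K'$. This proves Theorem D for all $g\ge2$. ∎

For positive integral $\ell$, consider the correlation functions that factor through the integrable quotient of $\mathbb M$. They are the Taylor expansions of generalized theta functions, and on them $\nabla^{\rm KZB}$ is the connection of [TUY]. For trivial $V$, Laszlo [La] identified this with Hitchin's connection. The Hitchin connections are thus obtained from the single form $\frac12\operatorname{ham}\langle K,K\rangle$.
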